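\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Qlb}{\overline{\mathbb Q}_\ell}
\newcommand{\D}{\mathrm D}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\NN}{\mathbb N}
\newcommand{\UU}{\mathbb U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\Mel}{\mathfrak M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\an}{\mathrm{an}}
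\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Generic vanishing on abeloid varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove generic vanishing for Zariski-constructible perverse sheaves on abeloid varieties over an algebraically closed $p$-adic field. The coefficients are $\ell$-adic or finite, and $\ell=p$ is allowed.

We show that the $\ell$-adic cohomology jump loci are finite unions of linear subsets. We obtain the optimal bounds for their codimension and for the growth of Betti numbers under multiplication by $n$. As an application, every connected rigid space that is finite over an abeloid variety has a finitely presented \'etale fundamental group.
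\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

After twisting by a generic local system of rank one, a perverse sheaf on a complex abelian variety has cohomology in degree zero only. This theorem is due to Kr\"amer--Weissauer \cite{KW} and Schnell \cite{Schnell}, who also showed that the exceptional twists form a finite union of translated subtori. It implies that perverse sheaves have non-negative Euler characteristic. Bhatt--Schnell--Scholze \cite{BSS} extended the vanishing to all compact complex tori and all fields of coefficients.

Let $C$ be a complete algebraically closed extension of $\Q_p$. The counterparts of compact complex tori over $C$ are the \emph{abeloid varieties}, that is, the connected smooth proper rigid analytic groups \cite{Lut}. Perverse sheaves on rigid spaces were constructed by Bhatt--Hansen \cite{BH}, so one can ask whether generic vanishing holds on an abeloid variety $A$. The known proofs do not apply. Those in \cite{KW,Schnell} need an ample line bundle. The one in \cite{BSS} uses that the universal cover is Stein, whereas an abeloid variety with good reduction is its own topological universal cover. Nor is there a Lefschetz principle attaching a complex torus to $A$.

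We answer the question affirmatively. Let $g=\dim A$, and let $\ell$ be any prime. Write $\Char(A)$ for the group of continuous characters $\chi\colon\pi_1(A)\to\Qlb^\times$, and $L_\chi$ for the associated local systems.

\begin{definition}
A subset of $\Char(A)$ is \emph{linear of codimension $2m$} if it has the form $\{\chi:\chi|_{\pi_1(K)}=\psi\}$, where $K\subset A$ is an abeloid subvariety of dimension $m$ and $\psi\in\Char(K)$. A subset is \emph{thin} if it is a finite union of linear subsets of positive codimension.
\end{definition}

For a Zariski-constructible $\Qlb$-complex $F$ on $A$ and integers $i$ and $t\geq1$, put
\[
S^i_t(F)=\{\chi\in\Char(A):\dim H^i(A,F\otimes L_\chi)\geq t\}.
\]

\begin{theorem}[Theorem \ref{thm:gv}]\label{intro:gv}
Let $A$ be an abeloid variety.
\begin{enumerate}
\item Each $S^i_t(F)$ is a finite union of linear subsets.
\item If $F$ is perverse, these linear subsets have codimension at least $2|i|$. In particular, $H^i(A,F\otimes L_\chi)=0$ for $i\neq0$ and $\chi$ outside a thin subset, and the Euler characteristic of $F$ is non-negative.
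\end{enumerate}
\end{theorem}

For finite coefficients we use the tower of multiplication maps $[n]\colon A\to A$. Its $\ell$-primary part is encoded in the \emph{Mellin transform} $\Mel(F)$, the cohomology of the twist of $F$ by the universal pro-$\ell$ character.

\begin{theorem}[Corollary \ref{cor:growth}, Theorem \ref{thm:mellin}]\label{intro:finite}
Let $\Lambda$ be a finite field of characteristic $\ell$, and let $P$ be a perverse $\Lambda$-sheaf on $A$.
\begin{enumerate}
\item There is a constant $c$ such that $\dim H^i(A,[n]^*P)\leq c\,n^{2g-2|i|}$ for all $i\in\Z$ and $n\geq1$.
\item The Mellin transform $\Mel(P)$ is a perfect complex over $R=\Lambda[[T_\ell A]]$ with no cohomology in negative degrees. The primes of $R$ at which its fibre has cohomology in degree $i$ form a closed set of codimension at least $2|i|$.
\end{enumerate}
\end{theorem}

The bounds are optimal: they are attained in degrees $\pm m$ by the shifted constant sheaf on an abeloid subvariety of dimension $m$. For abelian varieties, a growth estimate as in (1) was proved by Roy Choudhury--Shuddhodan \cite{RS}. Thus the new content of both theorems is the case where $A$ is not algebraic.

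The proofs rest on a description of the subvarieties of $A$ together with their divisors. Its first part is the analogue of a theorem of Ueno on complex tori \cite[\S10]{Ueno}.

\begin{theorem}[Theorem \ref{thm:alg}]
There is a smallest abeloid subvariety $K\subset A$ such that $A/K$ is an abelian variety. If an irreducible closed subspace $Z\ni0$ generates $A$, then $Z$ is stable under $K$, and so is every irreducible divisor in $Z$.
\end{theorem}

By purity, it follows that Zariski-constructible sheaves are built from local systems on abeloid bundles over algebraic varieties. These bundles need not split up to isogeny, because Poincar\'e reducibility fails. We therefore push forward to the base and apply an algebraic estimate that is uniform in the local system.

This uniformity has a further use. The \'etale fundamental group of a smooth proper rigid space is expected to be finitely generated, and perhaps finitely presented; see the introduction of \cite{AHLS}, where the tame quotient is studied. We prove the stronger form for the following class of spaces, with arbitrary singularities.

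\begin{theorem}[Theorem \ref{thm:pi1}]
If a connected rigid space $X$ admits a finite morphism to an abeloid variety, then $\pi_1(X)$ is a finitely presented profinite group.
\end{theorem}

\begin{remark}
Our method does not reach the fundamental group of a general proper rigid space. It is also confined to characteristic zero, where Riemann existence and the exponential map are available.
\end{remark}

\section{Prelude on abeloid varieties}

Rigid spaces are separated adic spaces locally of finite type over $C$. Closed subspaces are Zariski closed and reduced, and points are $C$-points unless stated otherwise. We use the proper mapping theorem, GAGA, generic smoothness and the theory of irreducible components without comment.

Let $A$ be an abeloid variety of dimension $g$. We need the following standard facts; see \cite[Chapter 7]{Lut}, \cite{BL} and \cite{HMW}.
\begin{itemize}
\item The group $A$ is commutative, and $[n]$ is finite \'etale of degree $n^{2g}$. These covers are cofinal among connected finite \'etale covers, so $\pi_1(A)=TA:=\lim_nA[n]\cong\widehat\Z^{2g}$.
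\item There is a dual abeloid variety $A^\vee$, with $A^{\vee\vee}=A$ and a functorial perfect pairing $TA\times TA^\vee\to\widehat\Z(1)$.
\item The theorem of the square holds.
\end{itemize}
Since $C$ has characteristic zero, closed subgroups and surjective homomorphisms are smooth, and the exponential map identifies a small ball in $\Lie A$ with an open subgroup of $A$.

\begin{lemma}\label{lem:quot}
Let $K\subset A$ be an abeloid subvariety. There is a surjective homomorphism $q\colon A\to A/K$ of abeloid varieties with kernel $K$. The sequence $0\to TK\to TA\to T(A/K)\to0$ is split exact.
\end{lemma}

\begin{proof}
As $K[n]\subset A[n]$ for all $n$, the module $TK$ is a direct summand of $TA$. Let $N$ be the identity component of the kernel of $A^\vee\to K^\vee$. Then $TN$ is the annihilator of $TK$. So the dual map $q\colon A\to N^\vee$ induces a surjection on Tate modules with kernel $TK$. This surjection splits because its target is free.

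Comparing ranks shows that $q$ is surjective. It also shows that $K$ and the identity component of $\ker q$ have the same dimension as their intersection, so they are equal. Since $K(C)$ is divisible, every connected component of $\ker q$ contains a torsion point. This point lies in $K$, because $K[n]\to A[n]\to N^\vee[n]$ is exact. Hence $\ker q=K$.
\end{proof}

For a closed subspace $Z\subset A$, let $\Stab(Z)$ be the closed subgroup of translations preserving $Z$. If $K\subset\Stab(Z)$, then $Z=q^{-1}(q(Z))$. Suppose that $Z$ is irreducible and contains $0$. The images of the alternating sum maps $Z^{2s}\to A$ form an increasing chain of irreducible closed subspaces. The chain stabilizes at an abeloid subvariety, which we call the one \emph{generated} by $Z$.

\section{Sheaves and their basic properties}\label{sec:sheaves}

A \emph{coefficient field} $\Lambda$ is a finite extension of $\F_\ell$ or of $\Q_\ell$, for some prime $\ell$. Put $\Lambda^\circ=\Lambda$ in the first case, and let $\Lambda^\circ$ be the ring of integers in the second.

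Let $X$ be proper. A \emph{stratification} of $X$ is a finite partition into smooth connected Zariski locally closed subspaces. We write $\D(X,\Lambda)$ for the bounded derived category of Zariski-constructible sheaves \cite[\S3]{BH}, that is, of sheaves which are local systems along some stratification. In the $\ell$-adic case it is obtained from $\D(X,\Lambda^\circ)$ by inverting $\ell$, so all our local systems have lattices. Every $\Qlb$-complex and every character is defined over a coefficient field, which we enlarge when necessary. If $\LL$ is a local system on a Zariski locally closed subspace, $\LL_!$ denotes its extension by zero. We write $h^i$ for $\dim_\Lambda H^i$.

We use the following results. All of them allow $\ell=p$, and they pass from finite to $\ell$-adic coefficients by taking limits.
\begin{enumerate}
\item[(S1)] Proper direct images preserve Zariski-constructibility, and their stalks are the cohomology of the fibres \cite[Theorems 3.10, 3.15]{BH}. A proper space of dimension $d$ has \'etale cohomological dimension at most $2d$ \cite[\S2.8]{Huber}.
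\item[(S2)] The higher direct images of a local system under a smooth proper morphism are local systems; see \cite[\S6.2]{Huber} for $\ell\neq p$ and \cite[Theorem 10.5.1]{SW} for $\ell=p$.
\item[(S3)] There is a Verdier duality $\DD$ on $\D(X,\Lambda)$, compatible with \'etale pullback and with twists by local systems \cite[Theorem 3.21]{BH}. One has $H^i(X,\DD F)\cong H^{-i}(X,F)^\vee$; for $\ell=p$ this is the main result of \cite{LRZ}.
\item[(S4)] Call $P$ \emph{perverse} if the supports of $\mathcal H^{-a}(P)$ and $\mathcal H^{-a}(\DD P)$ have dimension at most $a$, for all $a$. The perverse sheaves form the heart of a bounded t-structure \cite[\S4]{BH}.
\item[(S5)] If $V$ is an algebraic variety over $C$, then $V$ and $V^\an$ have the same finite \'etale covers \cite{Lut93}. If $V$ is proper, analytification preserves the cohomology of constructible sheaves \cite[Theorem 3.7.2]{Huber}.
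\item[(S6)] Removing a closed subspace of codimension at least two from a smooth rigid space does not change its finite \'etale covers. This follows from \cite[Theorem 1.6]{Hansen} and Zariski--Nagata purity.
\end{enumerate}

The next lemma is well known. We recall its proof.

\begin{lemma}\label{lem:kpi1}
Let $\LL$ be a local system on an abeloid variety $K$ of dimension $m$. Then $H^*(K,\LL)$ is the continuous cohomology of $TK$ with values in $\LL_0$. In particular, $h^a(K,\LL)\leq\binom{2m}{a}\rk\LL$. Moreover, $H^*(K,\LL)=0$ unless the trivial representation is a subquotient of $\LL_0$.
\end{lemma}

\begin{proof}
The K\"unneth formula follows from (S1). It makes $H^*(K,\F_\ell)$ a connected graded bialgebra, on which $[n]^*$ is the $n$-th convolution power of the identity. Write $\mathrm{id}=\varepsilon+\eta$, where $\varepsilon$ is the projection to degree zero. Then $[\ell^s]^*=\varepsilon+\eta^{*\ell^s}$, and $\eta^{*\ell^s}$ vanishes in degrees below $\ell^s$.

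Every finite local system is trivialized by some $[n]$. So its higher cohomology vanishes in the limit over the tower, and the Hochschild--Serre spectral sequence gives the first assertion. The others follow because the cohomology of $\widehat\Z^{2m}$ is computed by a Koszul complex.
\end{proof}

\section{Algebraization}\label{sec:alg}

This section reduces the study of Zariski-constructible sheaves on $A$ to local systems on abeloid bundles over affine varieties.

\begin{theorem}\label{thm:alg}
Let $A$ be an abeloid variety. There is a smallest abeloid subvariety $K\subset A$ such that $A/K$ is an abelian variety. Let $Z\subset A$ be an irreducible closed subspace which contains $0$ and generates $A$.
\begin{enumerate}
\item The subspace $Z$ is stable under $K$.
\item Every irreducible closed subspace $D\subset Z$ of codimension one is stable under $K$.
\end{enumerate}
\end{theorem}

\subsection{Meromorphic functions}
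Two lemmas precede the proof. For an irreducible reduced proper space $Z$ of dimension $d$, let $\cM(Z)$ be its field of meromorphic functions. Call $Z$ \emph{Moishezon} if there are $f_1,\dots,f_d\in\cM(Z)$ with $df_1\wedge\dots\wedge df_d\neq0$. A product of Moishezon spaces is Moishezon.

\begin{lemma}\label{lem:moish}
An irreducible closed subspace $Z\subset A$ with finite stabilizer is Moishezon.
\end{lemma}

\begin{proof}
Let $\omega_1,\dots,\omega_g$ be a basis of the invariant $1$-forms on $A$. They are closed, and they generate $\Omega^1_Z$. So the meromorphic vector fields on $Z$ form an $\cM(Z)$-vector space $\mathfrak t$ of dimension $\dim Z$. We embed it in $\cM(Z)^g$ by $v\mapsto(\omega_j(v))_j$. Let $\mathfrak n\subset\mathfrak t$ be the subspace of vector fields that kill every element of $\cM(Z)$. We must show that $\mathfrak n=0$.

Let $v\in\mathfrak n$ and $w\in\mathfrak t$. For $f\in\cM(Z)$ we have $[w,v]f=w(vf)-v(wf)=0$, so $[w,v]\in\mathfrak n$. Since $\omega_j$ is closed and $v$ kills the meromorphic function $\omega_j(w)$,
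\[
\omega_j([w,v])=w(\omega_j(v))-v(\omega_j(w))=w(\omega_j(v)).
\]
Thus $\mathfrak n\subset\cM(Z)^g$ is stable under applying $w$ to each coordinate.

Suppose that $\mathfrak n\neq0$, and let $v$ belong to its reduced row echelon basis. Applying any $w\in\mathfrak t$ to the coordinates of $v$ gives an element of $\mathfrak n$ whose pivot coordinates vanish, hence zero. So the coordinates of $v$ are constant. In other words, a nonzero invariant vector field $\partial$ on $A$ is tangent to the smooth locus of $Z$.

Fix a disc on which $t\mapsto\exp(t\partial)$ is defined and injective. For a smooth point $z\in Z$, the curve $t\mapsto z+\exp(t\partial)$ lies in $Z$ to infinite order at $t=0$. By the identity theorem it lies in $Z$. As smooth points are Zariski dense, every $\exp(t\partial)$ stabilizes $Z$. This contradicts the finiteness of $\Stab(Z)$.
\end{proof}

\begin{lemma}\label{lem:image}
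Let $\sigma\colon W\to B$ be a surjective morphism from a Moishezon space to an abeloid variety. Then $B$ is an abelian variety.
\end{lemma}

\begin{proof}
Put $d=\dim W$ and $b=\dim B$. We first reduce to $d=b$. Choose a smooth point $w\in W$ at which $\sigma$ is smooth and at which some $f_1,\dots,f_d\in\cM(W)$ are regular and form local coordinates vanishing at $w$. After reordering, $f_{b+1},\dots,f_d$ are local coordinates on the fibre of $\sigma$. The coherent ideals $\cO_W\cap f_j\cO_W$ with $j>b$ define a closed subspace. Let $W'$ be its irreducible component through $w$. The functions $f_1,\dots,f_b$ show that $W'$ is Moishezon. The map $W'\to B$ is \'etale at $w$, hence surjective. So we may replace $W$ by $W'$.

Next we show that $B$ is Moishezon. Let $f\in\cM(W)$ have ideal of denominators $\mathcal I$. The inclusion $\sigma_*\mathcal I\subset\sigma_*\cO_W$ is an equality outside the image of the zero locus of $\mathcal I$, which has dimension less than $b$. So multiplication by $f$ is a meromorphic endomorphism of the coherent sheaf $\sigma_*\cO_W$. By Cayley--Hamilton, $f$ is algebraic over $\cM(B)$. Differentiating its minimal polynomial shows that $df$ lies in the span of the differentials of elements of $\cM(B)$. Hence there are $u_1,\dots,u_b\in\cM(B)$ with $du_1\wedge\dots\wedge du_b\neq0$.

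The rest is the classical argument for abelian varieties. Let $D$ be the union of the polar divisors of the $u_j$, and let $N$ be the identity component of $\Stab(D)$. A coset of $N$ which is not contained in $D$ is disjoint from $D$, so the $u_j$ are constant on it. This forces $N=0$.

By the theorem of the square, the sum of the two translates $D+a$ and $D-a$ lies in the linear system $|2D|$. Given $x\in B$, we can choose $a$ such that neither translate contains $x$. Hence $|2D|$ defines a morphism $\varphi$ to a projective space.

Let $Y$ be an irreducible component of a fibre of $\varphi$. Take $x\in Y$ and $a$ as above. Then $D+a$ misses $Y$, so the difference set $D-Y$ is not all of $B$. For each irreducible component $D'$ of $D$, the set $D'-Y$ is therefore irreducible and closed of dimension at most $b-1$. It contains the divisors $D'-y$ for $y\in Y$, so these all coincide. Thus $Y-Y\subset\Stab(D)$, and $Y$ is a point. So $\varphi$ is finite, and $B$ is projective by GAGA.
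\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Suppose that $A/K_1$ and $A/K_2$ are abelian varieties. The quotient of $A$ by the identity component of $K_1\cap K_2$ is finite over their product, so it is an abelian variety too. This gives the existence of $K$.

(1) Let $N$ be the identity component of $\Stab(Z)$. Then $Z/N\subset A/N$ has finite stabilizer, so it is Moishezon by Lemma \ref{lem:moish}. A power of it surjects onto $A/N$, which is therefore an abelian variety by Lemma \ref{lem:image}. Hence $K\subset N$.

(2) Choose $x\in D$, and let $A'$ be generated by $D-x$. If $A'=A$, apply (1) to $D-x$. Suppose that $A'\neq A$ and that $D$ is not stable under $K$. Then $D+K$ is irreducible, strictly contains $D$, and lies in $Z$ by (1). So $Z=D+K$.

The image of $Z$ in $A/A'$ is thus a coset of the image of $K$. It contains $0$ and generates $A/A'$, so $K\to A/A'$ is surjective. Consequently $K$ permutes the fibres of $Z\to A/A'$ transitively, and each fibre has codimension $\dim A/A'$ in $Z$. One of them contains $D$, so $\dim A/A'=1$. Proper curves are algebraic, whence $K\subset A'$. This contradicts the surjectivity of $K\to A/A'$.
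\end{proof}

\subsection{D\'evissage}

\begin{definition}\label{def:standard}
A subspace $U\subset A$ is \emph{standard} if it is a translate of $q^{-1}(V^\an)$, where
\begin{enumerate}
\item $K\subset A'\subset A$ are abeloid subvarieties such that $B=A'/K$ is an abelian variety,
\item $q\colon A'\to B$ is the quotient map, and
\item $V\subset B$ is a smooth connected affine locally closed subvariety.
\end{enumerate}
\end{definition}

\begin{corollary}\label{cor:standard}
Let $Z\subset A$ be irreducible and closed, and let $Z'\subsetneq Z$ be closed. Then $Z$ has a dense Zariski open subspace $U$ which is standard and meets $Z'$ in codimension at least two.
\end{corollary}

\begin{proof}
Translate so that $0\in Z$, and apply Theorem \ref{thm:alg} to the subvariety $A'$ generated by $Z$. By GAGA, $Z$ is the preimage of an algebraic subvariety of $B$. The components of $Z'$ of codimension one are preimages of proper subvarieties of $q(Z)$. Let $V$ be a nonempty smooth affine open subset of $q(Z)$ which avoids them.
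\end{proof}

Say that a sheaf on $A$ has \emph{type $(\cS,d,r)$} if it is a local system of rank at most $r$ on each stratum of the stratification $\cS$, and vanishes on the strata of dimension greater than $d$.

\begin{lemma}\label{lem:devissage}
Fix $\cS$ and $d\geq0$. There are finitely many standard subspaces $U_\alpha$ of dimension $d$, a stratification $\cS'$ and an integer $t$ with the following property. For every coefficient field and every sheaf $F$ of type $(\cS,d,r)$, there are local systems $\LL_\alpha$ of rank at most $r$ on $U_\alpha$ and sheaves $F',F''$ of type $(\cS',d-1,tr)$ such that
\begin{equation}\label{eq:devissage}
h^a(A,F\otimes\MM)\leq h^a(A,F'\otimes\MM)+h^{a-1}(A,F''\otimes\MM)+\sum_\alpha h^a(A,\LL_{\alpha!}\otimes\MM)
\end{equation}
for all $a$ and all local systems $\MM$ on $A$.
\end{lemma}

\begin{proof}
Let $Y$ be the union of the closures of the strata of dimension at most $d$. Each stratum $S_\alpha$ of dimension $d$ has a dense Zariski open subspace $W'_\alpha$ which is open in $Y$. Apply Corollary \ref{cor:standard} to the closure of $S_\alpha$ and the complement of $W'_\alpha$ in it. We obtain a standard subspace $U_\alpha$ in which the complement of $W_\alpha=W'_\alpha\cap U_\alpha$ has codimension at least two. None of these choices depends on $F$.

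By (S6), the local system $F|_{W_\alpha}$ extends to a local system $\LL_\alpha$ on $U_\alpha$. Put $G=\bigoplus_\alpha(F|_{W_\alpha})_!$. There are exact sequences
\[
0\to G\to F\to F'\to0,\qquad 0\to G\to\bigoplus_\alpha\LL_{\alpha!}\to F''\to0 .
\]
Let $\cS'$ be a refinement of $\cS$ for which all $W_\alpha$ and $U_\alpha$ are unions of strata, and let $t$ exceed the number of indices $\alpha$. Then $F'$ and $F''$ have the required type. The long exact sequences give \eqref{eq:devissage}.
\end{proof}

\section{Growth in towers}\label{sec:growth}

\begin{theorem}\label{thm:growth}
For every stratification $\cS$ of $A$ there is a constant $c$ with the following property. For every coefficient field, every sheaf $F$ of type $(\cS,d,r)$, every $n\geq1$ and every $i\in\Z$,
\[
h^{d+i}(A,[n]^*F)\leq c\,r\,n^{2g-2\max(i,0)}.
\]
\end{theorem}

We start with the algebraic case; compare \cite{RS}. We give a proof because we need a constant that does not depend on the local system. Bounding Betti numbers by Euler characteristics of linear sections is a method of Katz \cite{Katz}.

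\begin{proposition}\label{prop:algebraic}
Let $B$ be an abelian variety of dimension $b$ over $C$, and let $V\subset B$ be a smooth connected affine locally closed subvariety of dimension $e$. There is a constant $c$ such that
\[
h^{e+i}(B,[n]^*\NN_!)\leq c\,\rk(\NN)\,n^{2b-2i}
\]
for all coefficient fields, all local systems $\NN$ on $V$, all $n\geq1$ and all $i\geq0$. For $i<0$ the group vanishes.
\end{proposition}

\begin{proof}
In characteristic zero, local systems and their cohomology are invariant under extension of algebraically closed fields. So we may work over $\mathbb C$. Fix a projective embedding of $B$, with hyperplane class $\theta$. For given $n$, let $W_s$ be the intersection of $[n]^{-1}V$ with $s$ general hyperplanes, where $0\leq s\leq e$. It is smooth and affine of dimension $e-s$. We claim that its Euler characteristic satisfies
\begin{equation}\label{eq:euler}
|\chi_{\mathrm{top}}(W_s)|\leq c_1n^{2b-2s}
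\end{equation}
with $c_1$ independent of $n$.

Choose a smooth projective compactification of $V$ which maps to $B$ and has a strict normal crossings boundary. Let $f\colon Y\to B$ run through its closed strata, and put $Y_n=Y\times_{B,[n]}B$. By inclusion and exclusion, $\chi_{\mathrm{top}}(W_s)$ is a signed sum of the Euler characteristics of the preimages in the $Y_n$ of our linear section. These preimages are smooth of codimension $s$ by Bertini's theorem. Since $Y_n\to Y$ is \'etale, their Euler characteristics are
\[
\int_{Y_n}c(T_{Y_n})\,\frac{\theta^s}{(1+\theta)^s}=\int_B[n]^*\big(f_*c(T_Y)\big)\,\frac{\theta^s}{(1+\theta)^s}.
\]
Now $[n]^*$ acts on $H^{2a}(B,\Q)$ by $n^{2a}$, and only the terms with $a\leq b-s$ contribute. This proves \eqref{eq:euler}.

Let $r=\rk\NN$, let $\NN'$ be the dual of $[n]^*\NN$, and put $\beta_s=h^{e-s}(W_s,\NN')$. As $W_s$ is affine, its cohomology vanishes above degree $e-s$. The pair $(W_s,W_{s+1})$ is $(e-s-1)$-connected by the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, \S1.2]{GM}. Hence $h^{e-s-j}(W_s,\NN')\leq\beta_{s+j}$ for $j\geq0$. The Euler characteristic of $\NN'$ on $W_s$ is $r\chi_{\mathrm{top}}(W_s)$, so
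\[
\beta_s\leq c_1rn^{2b-2s}+\beta_{s+1}+\dots+\beta_e.
\]
Descending induction gives $\beta_s\leq2^{e-s}c_1rn^{2b-2s}$. Finally, $H^{e+i}(B,[n]^*\NN_!)$ is Poincar\'e dual to $H^{e-i}(W_0,\NN')$. The latter vanishes unless $0\leq i\leq e$, and then has dimension at most $\beta_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
We have $H^*(A,[n]^*F)=H^*(A,F\otimes[n]_*\Lambda)$. We argue by induction on $d$, the case $d<0$ being trivial. Apply \eqref{eq:devissage} with $\MM=[n]_*\Lambda$ and $a=d+i$. The first two terms on the right satisfy the required bound by induction.

It remains to treat $F=\LL_!$, where $\LL$ is a local system of rank at most $r$ on a fixed standard subspace $U$ of dimension $d$. Translations lift along $[n]$, so we may assume that $U=q^{-1}(V^\an)$, in the notation of Definition \ref{def:standard}. Put $m=\dim K$, $b=\dim B$ and $e=\dim V=d-m$.

The local system $[n]_*\Lambda$ is the regular representation of $TA/n$. Choose a splitting $TA'\cong TK\times TB$, and let $\MM_n$ be the local system on $A'$ given by the regular representation of $TK/n$. As $TA'$ is a direct summand of $TA$, the restriction of $[n]_*\Lambda$ to $A'$ is a direct sum of $n^{2(g-m-b)}$ copies of $\MM_n\otimes q^*[n]_*\Lambda$.

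By (S1) and (S2), we have $R^aq_*(\LL_!\otimes\MM_n)=\NN_{a!}$ for a local system $\NN_a$ on $V^\an$. It is algebraic by (S5). Its stalks have the form
\[
H^a(K,\LL'\otimes[n]_*\Lambda)=H^a(K,[n]^*\LL'),
\]
where $\LL'$ is the restriction of $\LL$ to a fibre of $q$. By Lemma \ref{lem:kpi1}, its rank is at most $\binom{2m}{a}r$, whatever the value of $n$. The Leray spectral sequence and the projection formula give
\[
h^{d+i}(A,[n]^*\LL_!)\leq n^{2(g-m-b)}\sum_{a=0}^{2m}h^{e+(i+m-a)}(B,[n]^*\NN_{a!}).
\]
Put $j=i+m-a$. By (S5) and Proposition \ref{prop:algebraic}, only the terms with $j\geq0$ are nonzero, and each contributes at most a constant times $r\,n^{2g-2(m+j)}$. Since $j\geq0$ and $a\leq2m$, we have $m+j\geq\max(i,0)$.
\end{proof}

\begin{corollary}\label{cor:growth}
Let $P\in\D(A,\Lambda)$ be perverse. There is a constant $c$ with $h^i(A,[n]^*P)\leq c\,n^{2g-2|i|}$ for all $i$ and $n$.
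\end{corollary}

\begin{proof}
By (S3) we may assume that $i\geq0$. The left side is at most $\sum_ah^{a+i}(A,[n]^*\mathcal H^{-a}(P))$. The support of $\mathcal H^{-a}(P)$ has dimension at most $a$, so Theorem \ref{thm:growth} applies with $d=a$.
\end{proof}

\begin{corollary}
Let $f\colon X\to A$ be a morphism, with $X$ smooth, proper and of pure dimension $d$. Put $\delta=\dim(X\times_AX)-d$ and $X_n=X\times_{A,[n]}A$. Then
\[
h^{d+i}(X_n,\Lambda)=O\big(n^{2g-2(|i|-\delta)}\big)\qquad\text{for }|i|\geq\delta.
\]
\end{corollary}

\begin{proof}
By (S1), the stalk of $R^af_*\Lambda$ vanishes unless the fibre of $f$ has dimension at least $a/2$. So the support of this sheaf has dimension at most $d+\delta-a$. For $i\geq\delta$, apply Theorem \ref{thm:growth} and the Leray spectral sequence. The case $i\leq-\delta$ follows by Poincar\'e duality on $X_n$.
\end{proof}

\section{Vanishing theorems}\label{sec:gv}

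\subsection{The Mellin transform}
Let $R=\Lambda^\circ[[T_\ell A]]$, a power series ring in $2g$ variables over $\Lambda^\circ$. It is the limit of the finite local rings $R_s=(\Lambda^\circ/\ell^s)[T_\ell A/\ell^s]$. The tautological character $TA\to R_s^\times$ defines a local system $\UU_s$ of free $R_s$-modules of rank one.

\begin{definition}
The \emph{Mellin transform} of $F\in\D(A,\Lambda^\circ)$ is the complex of $R$-modules
\[
\Mel(F)=R\varprojlim_sR\Gamma(A,F\otimes^L_{\Lambda^\circ}\UU_s).
\]
\end{definition}

For algebraic tori, this construction is due to Gabber--Loeser \cite{GL}. In the language of \cite{HRS}, the next lemma says that the twist of $F$ by the universal character has a lisse, that is, dualizable, direct image on the point, with coefficients in the profinite ring $R$.

\begin{lemma}\label{lem:perfect}
The complex $\Mel(F)$ is perfect, and $\Mel(F)\otimes^L_RR_s=R\Gamma(A,F\otimes^L\UU_s)$.
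\end{lemma}

\begin{proof}
Put $M_s=R\Gamma(A,F\otimes^L\UU_s)$. By (S1), this complex is bounded with finite cohomology. Since the cohomological dimension is finite, its formation commutes with $-\otimes^L_{R_s}N$ for every $R_s$-module $N$. Taking for $N$ the residue field shows that $M_s$ is perfect, and taking $N=R_{s-1}$ shows that the $M_s$ are compatible.

The maps $R_{s+1}\to R_s$ are surjective with nilpotent kernel. Hence $\Perf(R)\to\lim_s\Perf(R_s)$ is an equivalence whose inverse is the derived limit; see \cite[Lemma 4.2]{Bhatt} or \cite[Lemma 2.2]{HRS}.
\end{proof}

\begin{theorem}\label{thm:mellin}
Let $\Lambda$ be finite, and let $P\in\D(A,\Lambda)$ be perverse. For every $i$, the closed set
\[
\Sigma^i=\{\mathfrak p\in\Spec R:H^i(\Mel(P)\otimes^L_R\kappa(\mathfrak p))\neq0\}
\]
has codimension at least $2|i|$. Moreover, $H^i(\Mel(P))=0$ for $i<0$, and the Euler characteristic of $P$ is non-negative.
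\end{theorem}

The proof uses a lemma from commutative algebra. For $\Lambda$ finite, let $\mm$ be the maximal ideal of $R$, and write $n=\ell^s$. Then $R_s=R/(x_1^n,\dots,x_{2g}^n)$ for \emph{every} regular system of parameters $x_1,\dots,x_{2g}$.

\begin{lemma}\label{lem:ca}
Let $\Lambda$ be finite, and let $M$ be a perfect complex over $R$. Suppose that $h^i(M\otimes^L_RR_s)=O(n^{2g-2i})$ for all $i\geq1$. Then the support of $H^i(M)$ has codimension at least $2i$, for all $i\geq1$.
\end{lemma}

\begin{proof}
Let $H$ be a finitely generated $R$-module of Krull dimension $e$. We first show that $\dim_\Lambda\Tor^R_*(H,R_s)=O(n^e)$. By prime avoidance, we can choose the parameters so that $H$ is finite over $R'=\Lambda[[x_1,\dots,x_e]]$. A finite free resolution of $H$ over $R'$ shows that the Koszul homology of $x_1^n,\dots,x_e^n$ on $H$ has total dimension $O(n^e)$. Adding one further element to a Koszul complex at most doubles the total dimension, which proves the estimate.

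Now use descending induction on $i$, and consider the spectral sequence $\Tor^R_a(H^j(M),R_s)\Rightarrow H^{j-a}(M\otimes^L_RR_s)$. The term $H^i(M)\otimes_RR_s$ emits no differentials, and it receives them only from terms with $j>i$. By the hypothesis, the induction and the first paragraph, it has dimension $O(n^{2g-2i})$. It surjects onto $H^i(M)/\mm^nH^i(M)$. So either $H^i(M)=0$, or its Hilbert--Samuel polynomial has degree at most $2g-2i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mellin}]
Put $M=\Mel(P)$. As a sheaf of $\Lambda$-modules, $\UU_s$ is isomorphic to $[n]_*\Lambda$. So Lemma \ref{lem:perfect} and Corollary \ref{cor:growth} give $h^i(M\otimes^LR_s)=O(n^{2g-2|i|})$ for all $i$. The dual complex $M^\vee$ satisfies the same estimate, because duality over the group algebra $R_s$ agrees with duality over $\Lambda$. Thus Lemma \ref{lem:ca} applies to both $M$ and $M^\vee$. For $i\geq1$ we have
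\[
\Sigma^i\subset\bigcup_{j\geq i}\Supp H^j(M),\qquad\Sigma^{-i}\subset\bigcup_{j\geq i}\Supp H^j(M^\vee),
\]
which proves the codimension bound.

As $R$ is regular, $\Ext^a_R(H^j(M^\vee),R)=0$ for $a<j$. Hence $M=M^{\vee\vee}$ has no cohomology in negative degrees. Finally, the Euler characteristic of $P$ is that of the generic fibre of $M$, which is concentrated in degree zero.
\end{proof}

\subsection{Jump loci}
We now take $\Qlb$-coefficients. We use the theorem of Kr\"amer--Weissauer and Schnell in the following form \cite{KW,Schnell}:
\begin{itemize}
\item[(GV)] If $P$ is a perverse $\Qlb$-sheaf on an abelian variety $B$ over $C$, then $H^i(B,P\otimes L_\chi)=0$ for $i\neq0$ and $\chi$ outside a thin subset of $\Char(B)$.
\end{itemize}
The references treat complex abelian varieties and complex coefficients. The stated form follows by the Lefschetz principle and the choice of an isomorphism $\Qlb\cong\mathbb C$.

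\begin{theorem}\label{thm:gv}
Let $F\in\D(A,\Qlb)$, $i\in\Z$ and $t\geq1$.
\begin{enumerate}
\item The set $S^i_t(F)$ is a finite union of linear subsets.
\item If $F$ is perverse, every linear subset of $S^i_t(F)$ has codimension at least $2|i|$, and the Euler characteristic of $F$ is non-negative.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:thin}
Let $P\in\D(A,\Qlb)$ be perverse. Then $H^i(A,P\otimes L_\chi)=0$ for $i\neq0$ and $\chi$ outside a thin subset.
\end{lemma}

\begin{proof}
By (S3) and (S4), it suffices to prove the following: if $F$ is a sheaf with support of dimension at most $d$, then $H^a(A,F\otimes L_\chi)=0$ for $a>d$ and $\chi$ outside a thin subset. By induction on $d$ and \eqref{eq:devissage}, we may assume that $F=\LL_!$ for a local system $\LL$ on a standard subspace of dimension $d$. After a translation, this subspace is $q^{-1}(V^\an)$.

If $K=0$, then $A'$ is an abelian variety. By (S5), the complex $\LL_![d]$ is algebraic, and it is perverse because $V$ is smooth and affine. So (GV) applies. The preimage in $\Char(A)$ of a thin subset of $\Char(A')$ is thin.

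If $K\neq0$, let $\psi_1,\dots,\psi_r$ be the characters of $TK$ that occur as subquotients of the restriction of $\LL$ to one fixed fibre of $q$. The characters $\chi$ with $\chi|_{TK}=\psi_j^{-1}$ for some $j$ form a thin subset. For every other $\chi$, the cohomology of $\LL\otimes L_\chi$ on this fibre vanishes by Lemma \ref{lem:kpi1}. As $V$ is connected, (S1) and (S2) give $Rq_*(\LL_!\otimes L_\chi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gv}]
We first record a semicontinuity property. Every character is the product of a character $\psi$ of finite order prime to $\ell$ and a character $\chi'$ of $T_\ell A$. The latter correspond to the $\Qlb$-points of $\Spec R[1/\ell]$. Choose a $\Lambda^\circ$-lattice in $F\otimes L_\psi$. By Lemma \ref{lem:perfect}, its Mellin transform is perfect, and reducing modulo powers of $\ell$ identifies its fibre at $\chi'$ with $R\Gamma(A,F\otimes L_{\psi\chi'})$.

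Hence $\chi'\mapsto h^i(A,F\otimes L_{\psi\chi'})$ is upper semicontinuous on the irreducible Jacobson scheme $\Spec R[1/\ell]$, and the Euler characteristic is independent of $\chi'$. The $\chi'$ for which $\psi\chi'$ lies in a given thin subset are contained in a proper closed subset.

(1) We use induction on $g$, the case $g=0$ being trivial. Apply Lemma \ref{lem:thin} to the perverse cohomology sheaves of $F$. We get a thin subset $\Theta$ outside of which the perverse spectral sequence degenerates. So for $\chi\notin\Theta$, the number $h^i(A,F\otimes L_\chi)$ is the Euler characteristic of ${}^p\mathcal H^i(F)\otimes L_\chi$.

This Euler characteristic is independent of $\chi\in\Char(A)$. Indeed, by the exact sequences in the proof of Lemma \ref{lem:devissage}, it suffices to check this for $\LL_!$, with $\LL$ a local system on a standard subspace. If $K=0$, the Euler characteristic of $\LL_!\otimes L_\chi$ is $\rk(\LL)\chi_{\mathrm{top}}(V)$. If $K\neq0$, it is $\chi_{\mathrm{top}}(V)$ times the alternating sum of the ranks of the $R^aq_*(\LL\otimes L_\chi)$. This sum is zero, because the stalks are computed by a Koszul complex.

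Thus $h^i(A,F\otimes L_\chi)$ has a constant value $t_0$ outside $\Theta$, and it is at least $t_0$ everywhere by semicontinuity. If $t\leq t_0$, then $S^i_t(F)=\Char(A)$, which is linear. If $t>t_0$, then $S^i_t(F)\subset\Theta$.

In the second case, write $\Theta$ as a finite union of cosets $\chi_j\cdot\Char(A/K_j)$ with $K_j\neq0$, using Lemma \ref{lem:quot}. Let $q_j\colon A\to A/K_j$ be the quotient map. By the projection formula,
\[
S^i_t(F)=\bigcup_j\chi_j\cdot S^i_t\big(Rq_{j*}(F\otimes L_{\chi_j})\big).
\]
The direct images are Zariski-constructible by (S1). A linear subset of $\Char(A/K_j)$ is linear in $\Char(A)$, so we conclude by induction.

(2) Suppose that $\chi\cdot\Char(A/K)\subset S^i_t(F)$, where $\dim K=m$. The sheaf $[n]_*\Qlb$ is the direct sum of the $L_\eta$ with $\eta^n=1$, and $n^{2g-2m}$ of these $\eta$ lie in $\Char(A/K)$. Corollary \ref{cor:growth} gives
\[
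n^{2g-2m}\leq h^i\big(A,[n]^*(F\otimes L_\chi)\big)\leq c\,n^{2g-2|i|}
\]
for all $n$. Hence $m\geq|i|$. Finally, the Euler characteristic of $F$ equals $h^0(A,F\otimes L_\chi)$ for any $\chi$ outside the thin subset of Lemma \ref{lem:thin}.
\end{proof}

\section{Fundamental groups}\label{sec:pi1}

\begin{theorem}\label{thm:pi1}
Let $f\colon X\to A$ be a finite morphism to an abeloid variety, with $X$ connected.
\begin{enumerate}
\item There is a constant $c$ such that $h^i(X,\LL)\leq c\,\rk\LL$ for all $i$, all primes $\ell$ and all $\F_\ell$-local systems $\LL$ on $X$.
\item The profinite group $\pi_1(X)$ is finitely presented.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:fg}
The group $\pi_1(X)$ is topologically finitely generated.
\end{lemma}

\begin{proof}
We first treat a standard subspace $U=q^{-1}(V^\an)$. Let $G$ be a finite quotient of $\pi_1(U)$, let $N\subset G$ be the image of the fundamental group of a fibre of $q$, and let $\LL$ be the local system $\F_2[G]$. By (S1) and (S2), $q^*q_*\LL$ is a local subsystem of $\LL$ with stalk $\F_2[G]^N$. So this subspace is stable under $G$. It follows that $N$ is normal and that $G/N$, which acts faithfully on the subspace, is a quotient of $\pi_1(V^\an)=\pi_1(V)$. Both $TK$ and $\pi_1(V)$ are finitely generated. Hence the number of generators of $G$ is bounded, and $\pi_1(U)$ is finitely generated.

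Next suppose that $X$ is normal. Put $Z=f(X)$, and choose a closed subspace $Z'\subsetneq Z$ outside of which $X\to Z$ is \'etale. Let $U$ be as in Corollary \ref{cor:standard}, and put $W=U\setminus Z'$. Then $\pi_1(W)=\pi_1(U)$ by (S6), so its open subgroup $\pi_1(f^{-1}W)$ is finitely generated. This subgroup surjects onto $\pi_1(X)$, because a connected finite \'etale cover of $X$ is irreducible and so stays connected over $f^{-1}W$.

In general we may assume that $X$ is reduced, and we argue as in \cite[IX, \S5]{SGA1}. Let $X'\to X$ be the normalization. Choose a base point in each component of $X'$, and a path from its image to the base point of $X$. Choose also a point in each connected component of $X'\times_XX'$, and join its two projections to the base points in $X'$. This gives finitely many loops in $X$.

Let $H\subset\pi_1(X)$ be the closed subgroup generated by these loops and by the fundamental groups of the components of $X'$. It is finitely generated. Let $Y\to X$ be a connected finite \'etale cover. An $H$-stable subset of its fibre defines an open and closed subspace of $Y\times_XX'$ whose two pullbacks to $Y\times_XX'\times_XX'$ agree. This subspace descends to an open and closed subspace of $Y$. So $H$ acts transitively on the fibre of every such $Y$, and $H=\pi_1(X)$.
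\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pi1}]
(1) Choose a stratification $\cS$ of $A$ such that the reduced preimage of each stratum is finite \'etale over it, of degree at most $\nu$, say. Then $f_*\LL$ has type $(\cS,g,\nu\rk\LL)$ for every $\LL$. Apply Theorem \ref{thm:growth} with $n=1$.

(2) We use Lubotzky's criterion \cite[Theorem 0.3]{Lub}, as Esnault--Shusterman--Srinivas do for algebraic varieties \cite{ESS}. It states that a finitely generated profinite group $\pi$ is finitely presented if there is a constant $c$ with $\dim H^2(\pi,M)\leq c\dim M$ for all primes $\ell$ and all finite continuous $\F_\ell[\pi]$-modules $M$. The group $\pi=\pi_1(X)$ is finitely generated by Lemma \ref{lem:fg}. The Hochschild--Serre spectral sequence embeds $H^2(\pi,M)$ in $H^2(X,M)$, so the required bound follows from (1).
\end{proof}

\end{document}
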